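\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\PH}{\mathcal{PH}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\vol}{\operatorname{vol}}

\title[Open and dense strong statistical stability]{Strong statistical stability is open and dense among partially hyperbolic maps that expand volume on average}
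\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth maps with an unstable cone field on compact manifolds of any dimension, with critical points allowed. For an open and dense set of such maps we prove the following. If volume grows on average along the orbits of unstable manifolds, then there are finitely many ergodic absolutely continuous invariant probability measures, their basins cover almost every point, and their densities depend continuously on the map in the $L^1$-norm. The densities are also stable under random and time-dependent perturbations. Nothing is assumed about tails, about recurrence to the critical set, or about the signs of the individual central Lyapunov exponents.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about how the statistics of a chaotic map respond to a change of the map. We deal with non-invertible maps in arbitrary dimension, which may fold the phase space along a critical set.

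Let $f$ be a smooth map of a compact Riemannian manifold $M$, and let $m$ be the normalized volume. The \emph{basin} of an invariant probability measure $\mu$ is the set of points $x$ for which $\frac1n\sum_{j<n}\delta_{f^j(x)}$ converges to $\mu$, and $\mu$ is \emph{physical} if its basin has positive volume. Ergodic absolutely continuous measures are physical. The programme of Palis \cite{P} asks for finitely many physical measures that describe almost every orbit and are stable under perturbation. For absolutely continuous measures one hopes for \emph{strong} statistical stability, which means continuity of the densities in $L^1$.

Viana \cite{V} constructed open sets of maps with critical points and several positive Lyapunov exponents. Their invariant densities were found by Alves \cite{A1} and shown to be strongly stable by Alves and Viana \cite{AV}. For the general non-uniformly expanding maps of \cite{ABV}, Alves \cite{A2} proved strong stability in every uniform family whose expansion and recurrence tails decay like $n^{-\gamma}$ with $\gamma>1$. This criterion requires all Lyapunov exponents to be positive. It also requires a tail estimate for all nearby maps, which is hard to obtain when there are critical points.

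Tsujii \cite{T1} used a different mechanism, the transversality of unstable curves with different pasts. He proved that a residual set of partially hyperbolic \emph{surface} maps have finitely many physical measures, and that those with positive sum of exponents are absolutely continuous. He expected continuous dependence on an open and dense set. He also pointed to essential difficulties when the central direction has dimension greater than one. In higher dimensions transversality has been used for skew products with linear contracting fibres \cite{BB} and for covering maps \cite{T2}. For diffeomorphisms, results such as \cite{AnV,CM} assume that the central exponents have definite signs. Zero exponents are allowed in recent work on random diffeomorphisms with a common invariant measure \cite{BEFR}.

Here we prove existence, finiteness and strong stability on an open and dense set, in all dimensions and with critical points. The only sign condition is on the \emph{sum} of the Lyapunov exponents. Explicit maps to which the method applies are given in the last section.

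\subsection{Partially hyperbolic maps}

The manifold $M$ has dimension $d\ge2$ and may have a boundary, so it can be a trapping region. All maps are $C^\infty$ maps from $M$ to its interior, and we use the $C^\infty$ topology. We write $J_f=|\det Df|$ and fix an integer $1\le u<d$.

\begin{definition}
A map $f$ is \emph{partially hyperbolic} if there is a continuous field of non-degenerate quadratic forms with $u$ positive squares whose non-negative cones $C(x)$ satisfy
\[
Df(x)\big(C(x)\setminus\{0\}\big)\subset\operatorname{int}C(f(x)),\qquad \|Df(x)v\|\ge\lambda\|v\|\quad\text{for }v\in C(x),
\]
for some $\lambda>1$ and some Riemannian metric. These maps form an open set $\PH$.
\end{definition}

No splitting or bunching is imposed on the remaining $d-u$ directions. Each pre-orbit $(x_{-n})_{n\ge0}$ of $f\in\PH$ determines a \emph{local unstable manifold}, a smooth $u$-dimensional disc centred at $x_0$ and tangent to the cones. Following \cite{PS}, a \emph{$u$-state} is an invariant probability measure that is an integral of absolutely continuous measures on local unstable manifolds.

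\begin{definition}
An invariant measure $\nu$ is \emph{volume expanding} if $\lim\frac1n\log J_{f^n}>0$ at $\nu$-almost every point. The map $f$ \emph{expands volume on average} if
\begin{equation}\label{e.vol}
\int\log J_f\,d\nu>0\qquad\text{for every $u$-state $\nu$.}
\end{equation}
\end{definition}

The normalized restriction of a $u$-state to an invariant set is a $u$-state, so \eqref{e.vol} says that all $u$-states are volume expanding. It holds if the central exponents of all $u$-states are non-negative. It also allows negative exponents, as long as the positive ones outweigh them. Some condition of this kind is needed, since every absolutely continuous invariant measure $\mu$ satisfies $\int\log J_f\,d\mu\ge0$.

\subsection{Statistical stability}

By a \emph{density} we mean a probability density with respect to $m$. Let $\Sigma(f)\subset L^1(m)$ be the convex set of $f$-invariant densities.

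\begin{definition}\label{d.stable}
We call $f$ \emph{sequentially stable} if every $\eps>0$ admits a neighbourhood $\cN$ of $f$ with the following property. For every sequence $g_1,g_2,\ldots$ in $\cN$ and every density $\varphi$, the measures $(g_j\circ\dots\circ g_1)_*(\varphi m)$ have densities $\rho_j$, and
\[
\limsup_{N\to\infty}\ \dist_{L^1}\Big(\frac1N\sum_{j=1}^N\rho_j,\ \Sigma(f)\Big)\le\eps.
\]
\end{definition}

Constant sequences show that every invariant density of every $g\in\cN$ then lies within $\eps$ of $\Sigma(f)$. If $f$ has only one invariant density, this is strong statistical stability in the sense of \cite{A2}. By convexity and Fatou's lemma, the same bound holds for the stationary densities of independent, identically distributed random maps in $\cN$. This is strong stochastic stability.

\begin{maintheorem}\label{t.A}
There is an open and dense set $\mathcal V\subset\PH$ such that the maps in $\mathcal V$ that expand volume on average form an open set, and each such map $f$ has the following properties.
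\begin{enumerate}
\item It has finitely many ergodic absolutely continuous invariant probability measures. Their basins cover $m$-almost all of $M$, and each of them is exact up to a finite period.
\item All maps $g$ near $f$ have the same number of such measures, and their densities depend continuously on $g$ in $L^1(m)$.
\item It is sequentially stable.
\end{enumerate}
\end{maintheorem}

The method also gives information without \eqref{e.vol}. Generically, weak statistical stability of a volume expanding measure implies strong stability.

\begin{maintheorem}\label{t.B}
For every $f$ in a residual subset of $\PH$ and every volume expanding $f$-invariant probability measure $\mu$, the following hold.
\begin{enumerate}
\item If $f_i\to f$ and $\mu_i$ are absolutely continuous $f_i$-invariant probability measures that converge weakly$^*$ to $\mu$, then $\mu$ is absolutely continuous and the densities converge in $L^1(m)$.
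\item If $\mu$ is physical, then it is absolutely continuous.
\end{enumerate}
\end{maintheorem}

\begin{remark}
We do not treat attractors that contract volume on average, and we obtain no rates. The criterion of \cite{A2} needs no cone field, so it is not contained in Theorem~\ref{t.A}.
\end{remark}

The proof rests on a dichotomy. An iterate of a smooth measure is a superposition of discs of bounded curvature. Averaging the projections onto their tangent planes gives a positive semi-definite tensor with bounded divergence. Where the planes span the tangent space, an inequality of Serre \cite{S} prevents the density from concentrating. Where they do not, we obtain an invariant measure on proper subspaces whose folding entropy is at least the growth rate of volume. We call it a narrow state, and we show that maps with narrow states are exceptional.

The dichotomy is modelled on the broad--narrow method of Bourgain and Guth \cite{BG}. Serre's argument has recently been applied to Kakeya inequalities for curves \cite{K}.

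\section{Unstable discs and bounded distortion}

The theorems are local in $f$ and do not depend on the metric. We therefore work in a small $C^2$-open set $\cN_0\subset\PH$. Its maps share the cone field and the constant $\lambda$, have $C^2$ norms and Lipschitz constants at most $L$, and send $M$ into a compact set $M_0\subset\operatorname{int}M$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Iteration of discs}

A $u$-plane is \emph{admissible} if it lies in the cone, and a smooth immersed $u$-disc is admissible if its tangent planes are. Fix a smooth field $E_*$ of admissible planes, and write $\pi_E$ for the orthogonal projection onto $E$. In normal coordinates at each of its points, a disc $D$ is a graph over its tangent plane. Let $\|D\|_k$ be the supremum of the norms of the $k$-jets of these graphs at the origin. A \emph{word} of length $n$ is a composition $G=g_n\circ\dots\circ g_1$ with letters $g_j\in\cN_0$.

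\begin{lemma}\label{l.standard}
There are constants $\theta\in(0,1)$, $\delta_0>0$, $K\ge1$ and $K_k$ such that the following hold for every word $G$ of length $n$ and every admissible disc $D$.
\begin{enumerate}
\item $\|\pi_{DG(x)E}-\pi_{DG(x)E'}\|\le K\theta^n$ for all admissible planes $E,E'$ at $x$.
\item If $n$ is large in terms of $k$ and $\|D\|_k$, then $\|G(D)\|_k\le K_k(1+\max_j\|g_j\|_{C^k})$. The local unstable manifolds of a map $g$ obey the same bound, with $g_j=g$.
\item If $n$ is large in terms of $\|D\|_2$, the image $\psi_n$ on $G(D)$ of a smooth density $\psi$ on $D$ satisfies $|\nabla\log\psi_n|\circ G\le K+\lambda^{-n}|\nabla\log\psi|$ where $\psi>0$.
\item The local unstable manifolds of radius $\delta_0$ of a map $f$ form a compact family in every $C^k$. If the letters of $G$ are close enough to $f$ and $n$ is large in terms of $\|D\|_{k+1}$, then every intrinsic $\delta_0$-ball of $G(D)$ that does not reach the boundary is as $C^k$-close as we wish to this family.
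\end{enumerate}
\end{lemma}

\begin{proof}
These are the standard estimates for the graph transform, which use invertibility only along the cones; see \cite{HPS}, and \cite[Section~3]{T1} for surface maps with critical points. We explain the form of the bound in (2). Differentiate $k\ge2$ times the graph transform of a word of fixed large length. The new $k$th derivative is a linear contraction applied to the old one, plus a polynomial in the derivatives of the letters and the lower derivatives of the graph. Give a derivative of order $j$ the weight $j-1$. Then each monomial has weight at most $k-1$. Define $\Lambda$ by $\Lambda^{k-1}=1+\max\|g_i\|_{C^k}$. Interpolation gives $\|g_i\|_{C^j}\le C\Lambda^{j-1}$ for $1\le j\le k$. Induction on $j$ then gives $\|G(D)\|_j\le C\Lambda^{j-1}$ for large $n$.
\end{proof}

A probability measure is \emph{admissible} if it is an integral of absolutely continuous measures on admissible discs. This includes $u$-states and absolutely continuous measures on $M$.

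\begin{lemma}\label{l.balls}
Let $\eta$ be admissible and let $\eps>0$. For all sufficiently long words $G$,
\[
G_*\eta\le C\int m_B\,d\omega(B)+\eta',\qquad\eta'(M)\le\eps.
\]
Here $\omega$ is a probability measure on balls as in Lemma~\ref{l.standard}(4), $m_B$ is the normalized volume of $B$, and $C$ depends only on $\cN_0$. If $\eta=\varphi m$ with $\varphi\in C_c^\infty(\operatorname{int}M)$, we can take $\eta'=0$.
\end{lemma}

\begin{proof}
After discarding mass $\eps$, we may assume that the discs have uniformly bounded $C^{k+1}$ norms and that the densities vanish within a definite distance of their boundaries. We may also assume that these densities are dominated by smooth positive densities $\psi$ with uniformly bounded $|\nabla\log\psi|$ and total mass at most $2$. For $\eta=\varphi m$ nothing has to be discarded: use a partition of unity subordinate to boxes foliated by admissible discs.

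For large $n$, the images of the supports are at intrinsic distance more than $2\delta_0$ from the boundaries, and $|\nabla\log\psi_n|\le K+1$. Choose the centre of $B$ according to $\psi_n$, among the points at distance more than $\delta_0$ from the boundary. The resulting average of the measures $m_B$ dominates a fixed multiple of $\psi_n$ on the images of the supports.
\end{proof}

Applying this to invariant measures and using Lemma~\ref{l.standard}(4), we obtain the following.

\begin{corollary}\label{c.ustates}
Absolutely continuous invariant probability measures are $u$-states. If $f_i\to f$, every weak$^*$ limit of $u$-states of $f_i$ is a $u$-state of $f$.
\end{corollary}

\subsection{The critical set}

\begin{definition}
A map $f$ is \emph{non-degenerate} if neither $\det Df$ nor its restriction to any local unstable manifold has a zero of infinite order.
\end{definition}

\begin{proposition}\label{p.nondeg}
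Non-degenerate maps are open and dense in $\cN_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.standard}(4), having no such zero in a given compact set $V$ is an open condition. It is therefore enough to prove density of this condition for a small compact neighbourhood $V$ of a given point $x_0$.

Admissible planes at $x_0$ are graphs over a fixed positive $u$-plane of the quadratic form. The vectors of the cone that project to a fixed unit vector of this plane form a compact subset of an affine hyperplane $\{\ell=1\}$. Take linear coordinates that are all close to $\frac32\ell$. If $V$ is small, every admissible plane over $V$ then contains a vector $v\in[1,2]^d$.

Let $N_{ij}$, $1\le i,j\le d$, be distinct powers of $10$, and put $\Xi_i(z)=\sum_jN_{ij}^{-1}\sin(N_{ij}z_j)$. Fix an integer $R\ge3$ and a cutoff $\chi$ equal to $1$ near $V$. In charts, set
\[
g(x)=f(x)+\delta^R\chi(x)\,\Xi(x/\delta).
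\]
Then $g\to f$ in $C^{R-1}$ as $\delta\to0$. Since $R$ is arbitrary, it suffices to show that $g$ is non-degenerate on $V$ for small $\delta$.

By Lemma~\ref{l.standard}(2), a local unstable manifold of $g$ through $x\in V$ contains a curve $\gamma$ with
\[
\gamma(0)=x,\qquad \gamma'(0)=v\in[1,2]^d,\qquad |\gamma^{(k)}(0)|\le C_k(1+\delta^{R-k}).
\]
Straight lines with direction $v$ also satisfy these conditions. So we only have to show that $\det Dg$ is not flat along any such curve.

We compute with jets at $s=0$ of an arbitrary fixed order. We have $Df(\gamma(\delta s))=P(s)+O(\delta^R)$, where $P$ is a matrix polynomial of degree less than $R$. Also $\gamma(\delta s)/\delta=x/\delta+sv+O(\delta)$. Hence
\[
Dg(\gamma(\delta s))=P(s)+\delta^{R-1}\big(Y(s)+O(\delta)\big),\qquad Y_{ij}(s)=\cos(\beta_{ij}+N_{ij}v_js),
\]
for some phases $\beta_{ij}$. Expand $\det(P+\delta^{R-1}Y)=\sum_Ic_I(s)Y^I$ in square-free monomials $Y^I$ of the entries of $Y$. The $c_I$ are polynomials of degree less than $dR$. They are not all zero, because the monomials of $\det Y$ have coefficients $\pm\delta^{d(R-1)}$. After division by $\max_I\|c_I\|$, the jet of $\det Dg(\gamma(\delta s))$ becomes
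\begin{equation}\label{e.jet}
\sum_I\hat c_I(s)\,Y^I(s)+O(\delta),\qquad\max_I\|\hat c_I\|=1.
\end{equation}

The frequencies of $Y^I(s)$ are the sums $\sum_{(i,j)\in I}\pm N_{ij}v_j$. Different sets $I$ have no frequency in common, because consecutive numbers $N_{ij}v_j$ have ratio at least $5$. So the sum in \eqref{e.jet} is a non-zero analytic function. Its parameters $(\hat c,\beta,v)$ range over a compact set. Hence there is an order $k_0$, independent of $\delta$, at which its jet is bounded away from zero. For small $\delta$ the error term cannot cancel this jet.
\end{proof}

The critical set of a non-degenerate map has zero volume, so such a map preserves absolute continuity. We shall use the elementary \emph{sublevel estimate}: if a function has bounded $C^{k+1}$ norm and its $k$-jet is everywhere bounded away from zero, then the set where its modulus is less than $t$ has volume $O(t^{1/k})$. Together with Lemmas~\ref{l.standard}(4) and~\ref{l.balls} it gives the next statement.

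\begin{corollary}\label{c.tail}
Every non-degenerate $f$ has a neighbourhood $\cN$ and constants $C,\alpha>0$ such that
\begin{equation}\label{e.tail}
\nu\{J_g<t\}\le Ct^\alpha\qquad\text{for all $t>0$ and $g\in\cN$}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item $\nu$ is a $u$-state of a map in $\cN$;
\item $\nu=G_*(\varphi m)$, where $\varphi\in C_c^\infty(\operatorname{int}M)$ is a density and $G$ is a word with letters in $\cN$ that is long enough in terms of $\varphi$.
\end{enumerate}
\end{corollary}

In particular, if $f_i\to f$ and $u$-states $\nu_i$ of $f_i$ converge to $\nu$, then $\int\log J_{f_i}\,d\nu_i\to\int\log J_f\,d\nu$. By Corollary~\ref{c.ustates}, \emph{condition \eqref{e.vol} is open among non-degenerate maps}.

\subsection{A tensor with bounded divergence}\label{s.tensor}

Fix non-degenerate maps $g_1,g_2,\ldots\in\cN_0$ and a density $\varphi\in C_c^\infty(\operatorname{int}M)$. Write $\varphi=\sum_a\varphi_a$, a finite sum in which each $\varphi_a\ge0$ is smooth and supported in a box smoothly foliated by admissible discs. Choose a random pair $(a,Y_0)$ with law $\varphi_a\,dm$, and let $E_0$ be the tangent plane at $Y_0$ of the foliation of box $a$. Put
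\[
Y_j=g_j(Y_{j-1}),\qquad E_j=Dg_j(Y_{j-1})E_{j-1}.
\]
Let $\rho_j$ be the density of $Y_j$, and define the positive semi-definite tensor
\[
T_j(y)=\rho_j(y)\,\EE[\pi_{E_j}\mid Y_j=y].
\]
For a tensor $T$, let $\|\Div T\|$ be the supremum of $\int\langle T,\nabla X\rangle\,dm$ over smooth vector fields $X$ with $|X|\le1$.

\begin{lemma}\label{l.div}
There is $C$, depending only on $\cN_0$, such that $\|\Div T_j\|\le C$ for all large $j$.
\end{lemma}

\begin{proof}
We have $\int\langle T_j,\nabla X\rangle\,dm=\EE[\operatorname{div}_{E_j}X(Y_j)]$. Disintegrate along the leaves. Let $D_j$ be the immersed image of a leaf, $\mathbf H$ its mean curvature vector, and $\psi_j$ the image of the compactly supported density $\psi$ on the leaf. The first variation formula gives
\[
\int_{D_j}\psi_j\operatorname{div}_{D_j}X=-\int_{D_j}\langle\nabla\psi_j+\psi_j\mathbf H,X\rangle .
\]
By Lemma~\ref{l.standard}(2) and (3), for large $j$ this is at most $C\int\psi+\lambda^{-j}\int|\nabla\psi|$. Now integrate over the leaves.
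\end{proof}

\section{Folding entropy}

Let $f$ be non-degenerate. Let $\cG$ be the compact space of pairs $z=(x,S)$, where $S\subsetneq T_xM$ is a proper subspace containing an admissible plane. Outside the critical set, $f$ induces the map
\[
F(x,S)=(f(x),Df(x)S).
\]
Let $\sigma$ be an $F$-invariant probability measure, and let $p(z)$ be the conditional probability of $z$ given $F(z)$. The \emph{folding entropy} of $\sigma$, a notion due to Ruelle \cite{R}, is
\[
H(\sigma)=\int-\log p\,d\sigma .
\]
Since $x$ and $F(z)$ determine $z$, this is also the conditional entropy of $x$ given $F(z)$.

\begin{definition}\label{d.narrow}
A \emph{narrow state} is an $F$-invariant probability measure $\sigma$ on $\cG$ whose projection $\nu$ to $M$ is a volume expanding $u$-state and which satisfies
\[
H(\sigma)\ge\int\log J_f\,d\nu .
\]
A non-degenerate map is \emph{transversal} if it has no narrow state.
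\end{definition}

A map $g\in\cN_0$ is injective on the ball of radius $cJ_g(x)$ about any point $x$. This allows us to pass to the limit in conditional probabilities.

\begin{lemma}\label{l.cond}
Let $g_i$ be maps, possibly random, that converge to $f$ uniformly in the random parameter. Let $X_i$ be random points with $\PP(J_{g_i}(X_i)<t)\le Ct^\alpha$ for all $t>0$. Let $Q_i$ be the conditional law of $X_i$ given a $\sigma$-algebra for which $g_i$ and $g_i(X_i)$ are measurable, and put $p_i=Q_i\{X_i\}$. Then the variables $\log p_i$ are uniformly integrable. If $(X_i,Q_i,p_i)\to(X,Q,p)$ in law, then $p=Q\{X\}>0$ almost surely.
\end{lemma}

\begin{proof}
The measure $Q_i$ is carried by the preimages of one point. At most $Ct^{-d}$ of them have $J_{g_i}\ge t$, so
\[
\PP(p_i<s)\le Ct^\alpha+Cst^{-d}.
\]
Taking $t=s^{1/(2d)}$ proves uniform integrability, and shows that $p>0$.

Both the point $X_i$ and the ball of radius $cJ_{g_i}(X_i)$ about it have $Q_i$-measure $p_i$. Realize the convergence almost surely, and note that $J_f(X)>0$. By the portmanteau theorem, all closed balls about $X$ have $Q$-measure at least $p$, and small open balls about $X$ have $Q$-measure at most $p$.
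\end{proof}

\begin{proposition}\label{p.open}
The transversal maps that expand volume on average form an open set.
\end{proposition}

\begin{proof}
Let $f$ be non-degenerate and satisfy \eqref{e.vol}; these conditions are open. Suppose that $f_i\to f$ and that $f_i$ has a narrow state $\sigma_i$, with projection $\nu_i$. Let $z_i=(X_i,S_i)$ have law $\sigma_i$. Let $z_i'=F_i(z_i)$, and let $Q_i$ be the conditional law of $X_i$ given $z_i'$. Pass to a limit $(z,z',Q,p)$ in law of $(z_i,z_i',Q_i,Q_i\{X_i\})$, and write $z=(X,S)$.

By \eqref{e.tail}, $J_f(X)>0$ almost surely. Hence $z'=F(z)$, and the law $\sigma$ of $z$ is $F$-invariant. Its projection $\nu$ is a $u$-state, and it is volume expanding by \eqref{e.vol}. Testing against continuous functions shows that $Q$ is the conditional law of $X$ given $(z',Q)$. Conditioning reduces entropy, so Lemma~\ref{l.cond} gives
\[
H(\sigma)\ge\EE[-\log Q\{X\}]=\lim H(\sigma_i)\ge\lim\int\log J_{f_i}\,d\nu_i=\int\log J_f\,d\nu .
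\]
Thus $f$ has a narrow state.
\end{proof}

\section{Compactness of densities}

In this section we show that transversality turns weak convergence into convergence in $L^1$.

\subsection{Two analytic facts}

The first fact controls concentration.

\begin{theorem}[Serre {\cite[Theorem 2.3]{S}}]
Let $T$ be an integrable, compactly supported field of positive semi-definite symmetric matrices on $\RR^d$ whose divergence is a finite measure. Then
\[
\int(\det T)^{1/(d-1)}\,dx\le c_d\,\|\Div T\|^{d/(d-1)}.
\]
\end{theorem}

The smooth case implies the general one, by mollification and Fatou's lemma. Using charts, cutoffs and Lemma~\ref{l.div}, we obtain
\begin{equation}\label{e.serre}
\int(\det T_j)^{1/(d-1)}\,dm\le C\qquad\text{for all large $j$,}
\end{equation}
with $C$ depending only on $\cN_0$.

The second fact controls oscillation. It is a variant of Allard's strong constancy lemma \cite{Al}, and the proof follows the method of \cite{Al,DR}.

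\begin{lemma}\label{l.compact}
Let $\rho_i$ be uniformly integrable densities that converge weakly to $\rho$. Let $T_i$ be symmetric tensors with $\sup_i\|\Div T_i\|<\infty$. Suppose that $\|T_i-A\rho_i\|_1\to0$, where $A$ is a bounded measurable tensor that is invertible almost everywhere on $\{\rho>0\}$. Then $\rho_i\to\rho$ in $L^1$.
\end{lemma}

\begin{proof}
We work in a chart. Along a subsequence, $|\rho_i-\rho|$ converges weakly in $L^1$ to some $w\le2\rho$, and $|\Div T_i|$ converges weakly$^*$ to a finite measure $\vartheta$. We must show that $w=0$ almost everywhere on $\{\rho>0\}$. Almost every $y$ in this set is a Lebesgue point of $\rho$, $w$ and $A$, has $A(y)$ invertible, and satisfies $\vartheta(B(y,r))=O(r^d)$. Fix such a point $y$ and a non-zero smooth cutoff $\chi\ge0$ in the unit ball.

Take $r_k\to0$ and then $i_k\to\infty$ fast enough. On the unit ball, the functions $\tilde\rho_k(z)=\rho_{i_k}(y+r_kz)$ and $\tilde T_k(z)=T_{i_k}(y+r_kz)$ are then bounded in $L^1$, and
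\[
\tilde\rho_k\to\rho(y)\text{ weakly}^*,\qquad\|\tilde T_k-A(y)\tilde\rho_k\|_1\to0,\qquad\|\Div\tilde T_k\|\to0 .
\]
Moreover $\int\chi\,|\tilde\rho_k-\rho(y)|\to w(y)\int\chi$.

Put $v_k=\chi\tilde\rho_k\ge0$. Since $A(y)$ is invertible, we can write $\nabla v_k=\Div e_k+\vartheta_k$, where $\|e_k\|_1\to0$, the $\vartheta_k$ are uniformly bounded measures, and everything is supported in the unit ball. After mollifying at a very small scale we may assume these objects smooth. Then
\[
v_k=\Delta^{-1}\operatorname{div}\Div e_k+\Delta^{-1}\operatorname{div}\vartheta_k .
\]
The first term tends to zero as a distribution. It also tends to zero in measure, by the weak $(1,1)$ inequality of Calder\'on and Zygmund. The second term is the convolution of $\vartheta_k$ with a locally integrable kernel, so it is precompact in $L^1_{\rm loc}$.

Along a subsequence, $v_k$ therefore converges in measure to its distributional limit $\chi\rho(y)$. The functions $v_k$ are non-negative and their integrals converge to that of the limit. By Scheff\'e's lemma they converge in $L^1$. Hence $w(y)=0$.
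\end{proof}

\subsection{The limit process}

The next proposition is the main step.

\begin{proposition}\label{p.key}
Let $f$ be transversal. For each $i$, let $\varphi_i$ be a density and $(g^i_j)_{j\ge1}$ a sequence of maps, with $g^i_j\to f$ as $i\to\infty$, uniformly in $j$. Let $\rho^i_j$ be the density of $(g^i_j\circ\dots\circ g^i_1)_*(\varphi_im)$. Then there are integers $N_i^0$ with the following property.

Suppose that $N_i\ge N_i^0$ and that the averages $\bar\rho_i=N_i^{-1}\sum_{j=1}^{N_i}\rho^i_j$ converge weakly$^*$ to a measure $\nu$. Then $\nu$ is a $u$-state of $f$. If $\nu$ is volume expanding, then $\bar\rho_i$ converges in $L^1$, and
\begin{equation}\label{e.tight}
\lim_{R\to\infty}\limsup_{i\to\infty}\frac1{N_i}\sum_{j=1}^{N_i}\|(\rho^i_j-R)^+\|_1=0 .
\end{equation}
\end{proposition}

\begin{proof}
Changing $\varphi_i$ by $1/i$ in $L^1$ does not affect the conclusions. So we assume that $\varphi_i\in C_c^\infty(\operatorname{int}M)$. We use the notation of Section~\ref{s.tensor} and often omit the index $i$.

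\smallskip
\emph{Step 1: the choice of $N_i^0$.} Take $n_i\ge i$ so large that Lemma~\ref{l.balls}, Lemma~\ref{l.div}, \eqref{e.tail} and \eqref{e.serre} apply at all times $j\ge n_i$. We also arrange that the distance from the balls of Lemma~\ref{l.balls} to the local unstable manifolds of $f$ tends to zero with $i$.

The conditional probability of the point $Y_{j-1}$ given $Y_j$ is
\begin{equation}\label{e.p}
\hat p_j=\frac{\rho_{j-1}(Y_{j-1})}{J_{g_j}(Y_{j-1})\,\rho_j(Y_j)} .
\end{equation}
By \eqref{e.tail} and the estimate in the proof of Lemma~\ref{l.cond}, the variables
\[
b_j=-\log\hat p_j-\log J_{g_j}(Y_{j-1})=\log\rho_j(Y_j)-\log\rho_{j-1}(Y_{j-1}),\qquad j>n_i,
\]
are uniformly integrable. Their sums telescope, and $\PP(\rho_N(Y_N)<t)\le t$. So the negative part of their average over $2n_i<j\le N$ tends to zero in probability as $N\to\infty$, and hence in $L^1$. Choose $N_i^0\ge3in_i$ so that this average has expectation at least $-1/i$ for all $N\ge N_i^0$.

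The limit $\nu$ is $f$-invariant because $N_i\to\infty$ and $g^i_j\to f$. It is a $u$-state by Lemma~\ref{l.balls}. From now on we assume that it is volume expanding. We may pass to subsequences, and we may take all time averages over $2n_i<j\le N_i$.

\smallskip
\emph{Step 2: passage to the limit.} Let $\tau$ be an independent random time, uniform in this range. For $|n|<n_i$, define $Z_n=(X_n,r_n,A_n,Q_n)$ by
\[
X_n=Y_{\tau+n},\qquad r_n=\rho_{\tau+n}(X_n),\qquad A_n=T_{\tau+n}(X_n)/r_n,
\]
with $Q_n$ the conditional law of $X_{n-1}$ given $(\tau,X_n)$. Put $p_n=\hat p_{\tau+n}$. We regard $r_n$ as a point of $[0,\infty]$, and we embed $M$ isometrically in a Euclidean space in order to compare tensors. All these variables then take values in compact metric spaces.

Along a subsequence they converge in law to a stationary process, which we again denote by $(Z_n,p_n)_{n\in\ZZ}$. The point $X_0$ has law $\nu$, and $X_{n+1}=f(X_n)$. By Lemma~\ref{l.standard}(1), the admissible plane
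\[
E^u=\lim_{k\to\infty}Df^k(X_{-k})E_*(X_{-k})
\]
exists. The limit process has the following properties.
\begin{enumerate}
\item[(a)] The conditional law of $X_{n-1}$ given $(Z_k)_{k\ge n}$ is $Q_n$, and $p_n=Q_n\{X_{n-1}\}>0$.
\item[(b)] $A_0=\EE[\pi_{E^u}\mid Z_0]$.
\item[(c)] $0<r_n\le\infty$ and $r_{n-1}=p_nJ_f(X_{n-1})\,r_n$.
\item[(d)] $A_n\ge L^{-2}p_n\,Df(X_{n-1})A_{n-1}Df(X_{n-1})^*$.
\item[(e)] $r_0<\infty$ almost surely on $\{\det A_0>0\}$.
\item[(f)] The variable $b=-\log p_0-\log J_f(X_{-1})$ is integrable, and $\EE b\ge0$.
\end{enumerate}

Before the limit, each $Z_k$ with $k\ge n$ is a function of $(\tau,X_n)$. Testing against continuous functions and using Lemma~\ref{l.cond} gives (a). The same testing gives (b), because $E_\tau$ is within $K\theta^k+o(1)$ of $Df^k(X_{-k})E_*(X_{-k})$. Property (c) follows from \eqref{e.p} and $\PP(r_n<t)\le t$.

For (d), use the inequality $\pi_{BE}\ge\|B\|^{-2}B\pi_EB^*$ with $B=Dg_{\tau+n}(X_{n-1})$, and keep only the contribution of the preimage $X_{n-1}$ to $A_n$. The resulting inequality passes to the limit.

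Inequality \eqref{e.serre} says that $\EE[(r_0\det A_0)^{1/(d-1)}]\le C$ before the limit, so (e) follows from Fatou's lemma. Finally, (f) follows from Step~1 and uniform integrability.

\smallskip
\emph{Step 3: there is no concentration.} Let $S_n$ be the range of $A_n$. By (d), $S_n\supset Df(X_{n-1})S_{n-1}$, and $Df(X_{n-1})$ is almost surely invertible. Thus $\dim S_n$ is non-decreasing. By stationarity it is constant, and so
\[
S_n=Df(X_{n-1})S_{n-1}.
\]
In particular, the event $\Omega=\{\det A_0=0\}$ is shift invariant.

Outside $\Omega$ we have $b=\log r_0-\log r_{-1}$, by (c) and (e). An integrable coboundary has zero integral on every invariant event, since its Birkhoff averages tend to zero in probability. Hence (f) gives $\EE[b\mathbf 1_\Omega]\ge0$.

Suppose that $\PP(\Omega)>0$, and let $\sigma$ be the law of $(X_0,S_0)$ conditioned on $\Omega$. By (b), $S_0\supset E^u$ almost surely, so $\sigma$ is an $F$-invariant measure on $\cG$. Its projection $\nu'$ is invariant and absolutely continuous with respect to $\nu$. It is therefore a volume expanding $u$-state. Both $\Omega$ and $(X_0,S_0)$ are determined by $Z_0$, so (a) gives
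\[
H(\sigma)\ge\EE[-\log p_0\mid\Omega]\ge\int\log J_f\,d\nu' .
\]
Thus $\sigma$ is a narrow state, contrary to the assumption.

We conclude that $A_0$ is invertible and $r_0<\infty$ almost surely. This proves \eqref{e.tight}. It follows that the $\bar\rho_i$ are uniformly integrable and converge weakly to a density $\rho$ with $\nu=\rho m$.

\smallskip
\emph{Step 4: there is no oscillation.} The conditional law of $X_{-1}$ given $X_0=y$ is the measure $\kappa_y$ on $f^{-1}(y)$ with weights $\rho(x)/(J_f(x)\rho(y))$. By (c),
\[
\log\frac{Q_0\{X_{-1}\}}{\kappa_{X_0}\{X_{-1}\}}=\log\frac{r_{-1}}{\rho(X_{-1})}-\log\frac{r_0}{\rho(X_0)} .
\]
The left side is integrable by Lemma~\ref{l.cond}, and the right side is a coboundary. So the expectation is zero. By (a), this expectation is the mean relative entropy of $Q_0$ with respect to $\kappa_{X_0}$. Therefore $Q_0=\kappa_{X_0}$ almost surely.

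Applying (a) successively with $n=0,-1,-2,\ldots$, we see that the conditional law of the whole past $(X_{-k})_{k\ge1}$ given $Z_0$ depends only on $X_0$. By (b), $A_0=A(X_0)$ for a bounded measurable tensor $A$. By Step~3, $A$ is invertible almost everywhere on $\{\rho>0\}$.

Write $(X_0^i,A_0^i)$ for the variables before the limit. For every continuous tensor $A'$ we have $\EE|A^i_0-A'(X^i_0)|\to\int|A-A'|\,d\nu$. Lusin's theorem and the uniform integrability of $\bar\rho_i$ then give $\EE|A^i_0-A(X^i_0)|\to0$. So the time averages $\bar T_i$ of the tensors $T^i_j$ satisfy $\|\bar T_i-A\bar\rho_i\|_1\to0$. Their divergences are bounded by Lemma~\ref{l.div}. Lemma~\ref{l.compact} now shows that $\bar\rho_i\to\rho$ in $L^1$.
\end{proof}

\subsection{A criterion for statistical stability}

Let $s(f)$ be the number of ergodic absolutely continuous invariant probability measures of $f$.

\begin{theorem}\label{t.criterion}
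Let $f$ be transversal and expand volume on average. Then $f$ has properties (1) and (3) of Theorem~\ref{t.A}, and $s(g)\le s(f)$ for all $g$ near $f$. If $g_i\to f$ and $s(g_i)=s(f)$, then the ergodic densities of $g_i$, suitably numbered, converge in $L^1$ to those of $f$.
\end{theorem}

\begin{proof}
All $u$-states of $f$ are volume expanding. So whenever $N_i\ge N_i^0$ in Proposition~\ref{p.key}, a subsequence of $\bar\rho_i$ converges in $L^1$ to an element of $\Sigma(f)$. If $f$ were not sequentially stable, we could choose $g^i_j$, $\varphi_i$ and $N_i\ge N_i^0$ with $\bar\rho_i$ at a definite distance from $\Sigma(f)$. This proves (3).

Taking $g^i_j=f$ shows that $\Sigma(f)$ is non-empty and compact. Mutually singular densities are at distance $2$, so a family of mutually singular elements of $\Sigma(f)$ has bounded cardinality. Hence $\Sigma(f)$ is a simplex with finitely many vertices, and these are the ergodic densities.

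Let $V$ be the complement of the union of their basins, an invariant set. If $m(V)>0$, then starting from $\mathbf 1_V/m(V)$ we obtain an element of $\Sigma(f)$ that vanishes outside $V$. This contradicts Birkhoff's theorem.

Let $\mu=\rho m$ be ergodic, and let $B$ be a set in its tail $\sigma$-algebra with $\mu(B)=\beta>0$. Write $B=f^{-j}(B_j)$. The iterates of $\rho\mathbf 1_B/\beta$ are $\rho_j=\rho\mathbf 1_{B_j}/\beta$, and so
\[
\|(\rho_j-R)^+\|_1\ge\frac12\int_{\{\rho>2R\beta\}}\rho_j\,dm .
\]
By ergodicity, the time averages of the right side tend to $\frac12\mu\{\rho>2R\beta\}$. If $\beta$ could be arbitrarily small, this would contradict \eqref{e.tight}. So the tail $\sigma$-algebra is finite, which means that $\mu$ is exact up to a finite period. This proves (1).

Finally, let $g_i\to f$, and suppose that each $g_i$ has $k$ distinct ergodic densities. By (3) and compactness, these converge along a subsequence to $k$ elements of $\Sigma(f)$ at mutual distance $2$. Hence $k\le s(f)$. If $k=s(f)$, the limits must be the vertices.
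\end{proof}

\section{Genericity}

It remains to show that narrow states are exceptional.

\begin{proposition}\label{p.generic}
The non-degenerate maps that have a narrow state form a meagre subset of $\cN_0$.
\end{proposition}

A narrow state produces a point with many preimages, each of which carries a covector from an exponentially small set. We perturb the map independently near these preimages. Using many preimages to beat a union bound is an idea of Tsujii \cite{T1}.

Let $q$ be a large integer, depending only on $\cN_0$, to be fixed at the end of the proof. A \emph{frame} consists of an integer $k\ge1$ and closed coordinate balls $B_1,\dots,B_q$, taken from a countable basis, whose doubles $2B_i$ are disjoint subsets of $\operatorname{int}M$. Put $B=\bigcup_i2B_i$. Let $\cN'\subset\cN_0$ be the open set of maps $g$ such that
\[
J_{g^k}>0\ \text{ on }B,\qquad g^j(B)\cap B=\emptyset\ \text{ for }0<j<k .
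\]

Put $\delta_n=e^{-\sqrt n}$. Let $\cB_n$ be the set of $g\in\cN'$ for which there are a covector $\xi\ne0$ at a point $y$ and points $z_i\in B_i\cap g^{-k}(y)$ such that
\begin{equation}\label{e.heavy}
\sum_x\frac1{J_{g^n}(x)}\ge\theta^{n/4}\qquad\text{for }i=1,\dots,q .
\end{equation}
Here, with $\zeta_i$ the unit covector in the direction of $\xi\circ Dg^k(z_i)$, the sum runs over the points $x\in M_0\cap g^{-n}(z_i)$ that satisfy
\begin{equation}\label{e.counted}
\begin{gathered}
J_{g^n}(x)\ge1,\qquad\|\zeta_i|_{Dg^n(x)E_*(x)}\|\le K\theta^n,\\
\dist\big(g^j(x),\{z_1,\dots,z_q\}\big)\ge\delta_n\quad\text{for }0\le j<n .
\end{gathered}
\end{equation}
For fixed $n$, preimages with $J_{g^n}\ge1$ are uniformly separated. Hence $\cB_n$ is closed in $\cN'$.

\begin{lemma}\label{l.inB}
If a non-degenerate map $g$ has a narrow state, then for some frame $g$ belongs to $\cB_n$ for all large $n$.
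\end{lemma}

\begin{proof}
Let $w_n=(X_n,S_n)$, $n\in\ZZ$, be the stationary process defined by the narrow state, and let $p_n$ be the conditional probability of $w_{n-1}$ given $w_n$. The variables $-\log p_n$ and $\log J_g(X_n)$ are integrable, by \eqref{e.tail} and Lemma~\ref{l.cond}. Let $h$ and $a$ be their Birkhoff limits. The invariant event $\{h\ge a\}$ has positive probability, and conditioning on it does not change $p_n$. So we may assume that $h\ge a>0$ almost surely.

We first show, by a form of the argument of Ornstein and Weiss \cite{OW}, that close returns are rare. Put $\eps=\delta_n^{1/2}$. We claim that
\begin{equation}\label{e.return}
\PP\big(\dist(X_{-j},X_0)<\eps\text{ for some }1\le j\le n\big)\to0 .
\end{equation}
By stationarity, the probability of being in a given ball and returning to it within $n$ steps is the same in both time directions. Cover $M$ by $\eps$-balls whose doubles have bounded overlap. It is then enough to bound the probability that $\dist(X_j,X_0)<4\eps$ for some $1\le j\le n$.

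Take $l=\lfloor c\sqrt n\rfloor$, with $c$ so small that $4L^l\eps\le\eps^{1/2}$ for large $n$. Let $D_j$ be the set of $(x,S)$ with $\dist(g^jx,x)<4\eps$ and $J_g(g^ix)\ge\eps^{1/4}$ for $0\le i<l$. Then $F^l$ is injective on $D_j$. Indeed, suppose that two points of $D_j$, over $x$ and $x'$, have the same image under $F^{i+1}$, with $i<l$. Then $g^{i+j}x=g^{i+j}x'$, so $\dist(g^ix,g^ix')\le2\eps^{1/2}$. By local injectivity, they have the same image under $F^i$.

It follows that $\PP(w_0\in D_j,\ p_1\cdots p_l\le n^{-2})\le n^{-2}$, and we sum this over $j\le n$. The probability that $p_1\cdots p_l>n^{-2}$ tends to zero because $h>0$. The probability that $J_g(X_i)<\eps^{1/4}$ for some $0\le i<l$ tends to zero by \eqref{e.tail}. This proves \eqref{e.return}. In particular, $X_0$ is almost surely not periodic.

Since $h>0$, for some $k$ the conditional law of $w_{-k}$ given $w_0=(y,S)$ has at least $q$ atoms, for a set of $(y,S)$ of positive measure. These atoms lie over distinct regular points $z_1,\dots,z_q$ of $g^k$. As $y$ is not periodic, $g^j(z_i)\ne z_{i'}$ for $0<j<k$. So there is a frame with $z_i\in B_i$ and $g\in\cN'$. By countability, one frame serves for a set $W$ of pairs $(y,S)$ of positive measure. We may assume that on $W$ each of the $q$ atoms has conditional probability at least some $s_0>0$.

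Let $\Gamma_n$ be the event that the return in \eqref{e.return} does not occur and that
\[
J_{g^n}(X_{-k-n})\ge1,\qquad\prod_{j=k}^{k+n-1}p_{-j}\le\frac{\theta^{-n/8}}{J_{g^n}(X_{-k-n})} .
\]
Since $h\ge a>0$, we have $\PP(\Gamma_n)\to1$. For large $n$ there is thus $(y,S)\in W$ for which $\Gamma_n$ has conditional probability at least $1-s_0/2$. Given any one of the $q$ atoms, it then has conditional probability at least $1/2$. The product above is the conditional probability of $w_{-k-n}$ given $w_{-k}$. So for each $i$, the values $x$ of $X_{-k-n}$ that occur in $\Gamma_n$ over the $i$th atom satisfy
\[
\sum_xJ_{g^n}(x)^{-1}\ge\tfrac12\theta^{n/8}\ge\theta^{n/4}.
\]

We check \eqref{e.counted} for these points. Choose $\xi\ne0$ vanishing on $S$. Then $\zeta_i$ vanishes on $Dg^n(x)S_{-k-n}$, and $S_{-k-n}$ contains an admissible plane. So the bound on $\zeta_i$ follows from Lemma~\ref{l.standard}(1). If $X_{-k-j}$ were within $\delta_n$ of some $z_{i'}$, with $1\le j\le n$, then $X_{-j}$ would be within $L^k\delta_n<\eps$ of $y$. This does not happen on $\Gamma_n$.
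\end{proof}

\begin{lemma}\label{l.notinB}
For every frame and every $g\in\cN'$ there are maps $g_n\to g$ with $g_n\notin\cB_n$ for all large $n$.
\end{lemma}

\begin{proof}
In this proof $C$ and $c$ may depend on $g$ and the frame, but not on $n$. Cover $\bigcup B_i$ by at most $C\delta_n^{-d}$ coordinate balls of radius $c\delta_n$, and let $U_e$ be the double of the ball with centre $e$. Let $\chi_e$ be a rescaled bump function, equal to $1$ on $U_e$, whose support has diameter less than $\delta_n/2$. With $\eta=e^{-n^{2/3}}$, set
\[
h_\omega(x)=x+\eta\sum_e\chi_e(x)\big(a_e+b_e(x-e)\big),\qquad g_\omega=g\circ h_\omega .
\]
The entries of the vectors $a_e$ and the matrices $b_e$ are independent and uniform in $[0,1]$. As $n\to\infty$, $g_\omega\to g$ in $C^\infty$, uniformly in $\omega$. It suffices to prove that $\PP(g_\omega\in\cB_n)\to0$.

For large $n$, the diffeomorphism $h_\omega$ preserves each $2B_i$ and is the identity outside $B$. So $g_\omega^k=g^k\circ h_\omega$ on $B$. Let $\Phi_\omega$ be the action of this local diffeomorphism on unit covectors. It is locally bi-Lipschitz, uniformly in $n$ and $\omega$.

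Fix centres $e_1,\dots,e_q$, one for each $B_i$. We estimate the probability that $g_\omega\in\cB_n$ with each $z_i$ in the small ball about $e_i$. Condition on the parameters at all other centres. Let $g_0$ be the map obtained by setting the parameters at $e_1,\dots,e_q$ equal to zero. For a unit covector $\zeta$ at $z$, put
\[
\Psi(z,\zeta)=\sum_xJ_{g_0^n}(x)^{-1},
\]
the sum being over the regular points $x\in g_0^{-n}(z)$ with $\|\zeta|_{Dg_0^n(x)E_*(x)}\|\le2K\theta^n$. By the change of variables formula, the integral of $\Psi$ over the unit cotangent bundle is at most $C\theta^n$. Hence
\[
\cH=\{\Psi\ge\tfrac12\theta^{n/4}\}\qquad\text{satisfies}\qquad\vol(\cH)\le C\theta^{3n/4}.
\]
Let $\cH_i$ be the part of $\cH$ over $U_{e_i}$. These sets do not depend on the remaining parameters.

Suppose that the event in question occurs. The orbits counted in \eqref{e.heavy} avoid the supports of $\chi_{e_1},\dots,\chi_{e_q}$ before time $n$. So they are orbits of $g_0$, with the same derivatives. At their initial points, $\|(Dg_0^n)^{-1}\|\le L^{(d-1)n}$, and the $C^2$ norm of $g_0^n$ grows at most exponentially, at a rate depending only on $\cN_0$.

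There is thus $\Lambda$, \emph{depending only on $\cN_0$}, such that the corresponding inverse branches are defined on the ball of radius $e^{-\Lambda n}$ about $z_i$ and have disjoint images. We may also assume that along them the Jacobians change by a factor at most $2$ and the planes by at most $K\theta^n/2$. Increasing $\Lambda$ if necessary, we find that $\cH_i$ contains the ball of radius $e^{-\Lambda n}$ about $(z_i,\zeta_i)$. The centres of these $q$ balls have the same image under $\Phi_\omega$. Therefore
\begin{equation}\label{e.lower}
\vol\Big(\bigcap_{i=1}^q\Phi_\omega(\cH_i)\Big)\ge c\,e^{-(2d-1)\Lambda n}.
\end{equation}

We now bound the expectation of this volume. For $z\in U_{e_i}$, the pair $(h_\omega(z),Dh_\omega(z))$ is an affine function of $(a_{e_i},b_{e_i})$ with Jacobian $\eta^{d+d^2}$. The action of matrices on a unit covector is a submersion. So for each fixed $(z,\zeta)$ over $U_{e_i}$, the random point $\Phi_\omega(z,\zeta)$ has a density bounded by $C\eta^{-d-d^2}$. For every measurable set $V$ this gives
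\[
\EE\vol\big(V\cap\Phi_\omega(\cH_i)\big)\le C\int_{\cH_i}\PP\big(\Phi_\omega(z,\zeta)\in V\big)\le C\eta^{-d-d^2}\vol(\cH)\vol(V).
\]
Hence almost every unit covector belongs to $\Phi_\omega(\cH_i)$ with probability at most $C\eta^{-d-d^2}\theta^{3n/4}$. The sets $\Phi_\omega(\cH_i)$ are independent, since the $i$th one depends only on $(a_{e_i},b_{e_i})$. Apply Markov's inequality to \eqref{e.lower} and sum over the choices of centres:
\[
\PP(g_\omega\in\cB_n)\le C\,\delta_n^{-dq}\,e^{(2d-1)\Lambda n}\big(\eta^{-d-d^2}\theta^{3n/4}\big)^q .
\]
Both $\delta_n^{-1}$ and $\eta^{-1}$ are $e^{o(n)}$. The right side therefore tends to zero, once $q$ is fixed so that $\frac34q\,|\log\theta|>(2d-1)\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.generic}]
For each frame and each $n_0$, the set $\bigcap_{n\ge n_0}\cB_n$ is closed in $\cN'$, and it has empty interior by Lemma~\ref{l.notinB}. By Lemma~\ref{l.inB}, these countably many sets contain every map with a narrow state.
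\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Let $\mathcal U\subset\cN_0$ be the open set of non-degenerate maps that expand volume on average. By Propositions~\ref{p.open} and~\ref{p.generic} and Baire's theorem, the transversal maps are open and dense in $\mathcal U$. By Theorem~\ref{t.criterion} they satisfy (1) and (3), and on them $s$ is an upper semicontinuous function with values in the positive integers. So $s$ is locally constant on an open and dense subset $\mathcal U'$ of them. On $\mathcal U'$, Theorem~\ref{t.criterion} also gives (2).

By Proposition~\ref{p.nondeg}, the union of $\mathcal U'$ with the set of non-degenerate maps outside the closure of $\mathcal U$ is open and dense in $\cN_0$. Let $\mathcal V$ be the union of these sets as $\cN_0$ varies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Transversal maps are residual, by Propositions~\ref{p.nondeg} and~\ref{p.generic}. For (1), apply Proposition~\ref{p.key} with $g^i_j=f_i$ and $\varphi_i=d\mu_i/dm$. For (2), apply it with $g^i_j=f$ and with $\varphi_i$ the normalized indicator function of the basin of $\mu$.
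\end{proof}

\section{An example}

Transversality can be checked directly for skew products of Viana type, with fibres of any dimension and a base of large degree. Let $N\subset\RR^{d-1}$ be a compact domain with smooth boundary. Let $P\colon\RR^{d-1}\to\RR^{d-1}$ be a polynomial map and $\phi\colon\RR/\ZZ\to\RR^{d-1}$ a real-analytic curve, with $P(N)+\phi(\RR/\ZZ)\subset\operatorname{int}N$. For an integer $b\ge2$, define on $M=\RR/\ZZ\times N$ the map
\[
f_b(t,x)=\big(bt,\ P(x)+\phi(t)\big).
\]

\begin{theorem}\label{t.example}
Suppose that the curve $\phi$ lies in no affine hyperplane, and that no translate $v+\phi$ with $v\in P(N)$ lies in the critical set of $P$. Then, for all large $b$, the map $f_b$ is partially hyperbolic and transversal, and it expands volume on average. Hence Theorem~\ref{t.criterion} applies to $f_b$ and to all maps near it.
\end{theorem}

\begin{proof}
The constants below do not depend on $b$. By analyticity and compactness, there is $k\ge1$ such that the $k$-jets of the functions
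\[
t\mapsto\det DP(v+\phi(t)),\qquad t\mapsto\langle\xi',\phi'(t)\rangle-a
\]
are bounded away from zero, uniformly in $t$, $v\in P(N)$, $|\xi'|=1$ and $a\in\RR$.

For large $b$ the cone $|\dot x|\le|\dot t|$ is invariant and expanded. Unstable manifolds are graphs $x=\gamma(t)$, and each satisfies $\gamma(bt)=P(\tilde\gamma(t))+\phi(t)$ for another such graph $\tilde\gamma$. By induction, their derivatives of orders $1$ to $k+1$ are $O(1/b)$. So the functions $\det DP\big(P(\tilde\gamma(t))+\phi(t)\big)$ also have $k$-jets bounded away from zero. Since moreover $\det DP$ is a non-zero polynomial, $f_b$ is non-degenerate.

Let $\nu$ be a $u$-state. The base map is linear, so pushing $\nu$ forward shows that it is a limit in total variation of averages of the measures $dt$ on unstable graphs over $[0,1]$. One more iterate and the sublevel estimate give $\nu\{|\det DP|<s\}\le Cs^{1/k}$. Hence
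\begin{equation}\label{e.exvol}
\int\log J_{f_b}\,d\nu\ge\log b-C,
\end{equation}
which is positive for large $b$.

Let $\sigma$ be an $F$-invariant probability measure on $\cG$. Almost every subspace is an image under $F$, so it contains a line of slope $O(1/b)$. Given $(t_0,y,S)$, choose a covector $(\xi_0,\xi')$ vanishing on $S$, with $|\xi'|=1$. The preimages $(t,x)$ that carry the conditional measure satisfy
\[
b\,\xi_0+\langle\xi',\phi'(t)\rangle=O(1/b).
\]
The same relation holds on the interval of length $1/b$ about each such $t$. By the sublevel estimate, it holds for at most $Cb^{1-1/k}$ of the $b$ preimages $t$ of $t_0$. For each $t$, B\'ezout's theorem bounds the number of regular solutions $x$ of $P(x)=y-\phi(t)$. Thus
\[
H(\sigma)\le(1-1/k)\log b+C .
\]
By \eqref{e.exvol}, $\sigma$ is not a narrow state when $b$ is large. The last assertion follows from Proposition~\ref{p.open}.
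\end{proof}

For instance, take $P_j(x)=a_j-x_j^2$ with \emph{arbitrary} parameters $a_j\in(0,2)$. Let $N$ be a product of trapping intervals with its corners rounded, and let
\[
\phi(t)=\alpha\big(\cos2\pi t,\ \cos4\pi t,\ \dots,\ \cos2(d-1)\pi t\big)
\]
with $\alpha>0$ small. The hypotheses of Theorem~\ref{t.example} hold, and they persist when a small polynomial coupling is added to $P$. In contrast with \cite{V}, nothing is assumed about the critical orbits, but the degree $b$ depends on $\alpha$.

\begin{thebibliography}{BEFR}

\bibitem[Al]{Al} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44, Amer. Math. Soc., 1986.

\bibitem[A1]{A1} J. F. Alves, \emph{SRB measures for non-hyperbolic systems with multidimensional expansion}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

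\bibitem[A2]{A2} J. F. Alves, \emph{Strong statistical stability of non-uniformly expanding maps}, Nonlinearity 17 (2004).

\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).

\bibitem[AV]{AV} J. F. Alves, M. Viana, \emph{Statistical stability for robust classes of maps with non-uniform expansion}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[AnV]{AnV} M. Andersson, C. H. V\'asquez, \emph{Statistical stability of mostly expanding diffeomorphisms}, Ann. Inst. H. Poincar\'e C 37 (2020).

\bibitem[BB]{BB} C. Bocker, R. Bortolotti, \emph{Higher-dimensional attractors with absolutely continuous invariant probability}, arXiv:1701.08342.

\bibitem[BG]{BG} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

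\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, \emph{Absolute continuity of invariant measures for random diffeomorphisms}, arXiv:2610.22654.

\bibitem[CM]{CM} Y. Cao, Z. Mi, \emph{Physical measures for partially hyperbolic systems with $u$-definite subbundles}, arXiv:2610.24743.

\bibitem[DR]{DR} G. De Philippis, F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[K]{K} \emph{Endpoint curved Kakeya--Brascamp--Lieb inequalities and low regularity}, preprint, arXiv:2612.20799.

\bibitem[OW]{OW} D. Ornstein, B. Weiss, \emph{Entropy and data compression schemes}, IEEE Trans. Inform. Theory 39 (1993).

\bibitem[P]{P} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).

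\bibitem[PS]{PS} Ya. Pesin, Ya. Sinai, \emph{Gibbs measures for partially hyperbolic attractors}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem[R]{R} D. Ruelle, \emph{Positivity of entropy production in nonequilibrium statistical mechanics}, J. Statist. Phys. 85 (1996).

\bibitem[S]{S} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e C 35 (2018), 1209--1234.

\bibitem[T1]{T1} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).

\bibitem[T2]{T2} M. Tsujii, \emph{Virtually expanding dynamics}, Kyushu J. Math. 77 (2023).

\bibitem[V]{V} M. Viana, \emph{Multidimensional nonhyperbolic attractors}, Publ. Math. IH\'ES 85 (1997).

\end{thebibliography}

\end{document}
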